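\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hotimes}{\mathbin{\widehat{\otimes}}}

\DeclareMathOperator{\RG}{RG}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Rank gradient of Poincar\'e duality groups]{Rank gradient of pro-$p$ Poincar\'e duality groups via Massey products}
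\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Singer conjecture predicts that the $L^2$-Betti numbers of a closed aspherical manifold vanish outside the middle degree.
A proof in dimension four has recently been announced.
Its analogue for pro-$p$ Poincar\'e duality groups concerns the growth of mod $p$ cohomology along open subgroups.
We prove this analogue in degree one, for all primes $p$ and all dimensions at least three, provided that the group is virtually residually torsion-free $p$-adic analytic.
As a consequence, for every $n \geq 4$ we obtain a Poincar\'e algebra of dimension $n$ over $\Q$ that is not the rational cohomology ring of any finite complex.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $p$ be a prime number and $G$ an infinite, finitely generated pro-$p$ group.
We put $h^i(G) = \dim_{\F_p} H^i(G, \F_p)$, so that $h^1(G)$ and $h^2(G)$ are the minimal numbers of generators and of relations.
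The {\it rank gradient} of $G$ is
\[
\RG(G) = \inf_U \frac{h^1(U) - 1}{[G: U]},
\]
where $U$ runs over the open subgroups of $G$.
It plays the role that the first $L^2$-Betti number plays for discrete groups.

A {\it Poincar\'e algebra of dimension $n$} over a field $K$ is a finite-dimensional graded-commutative algebra $A = \bigoplus_{i = 0}^n A^i$ with $A^0 = K$ and $\dim_K A^n = 1$ whose multiplication pairings $A^i \times A^{n-i} \to A^n$ are perfect.
We call $G$ a {\it $PD_n$ group} if $H^*(G, \F_p)$ is such an algebra.
These groups are the pro-$p$ counterparts of closed aspherical $n$-manifolds.

For a closed aspherical manifold, the Singer conjecture says that the $L^2$-Betti numbers vanish outside the middle degree.
In dimension four it implies that the Euler characteristic $\chi$ is non-negative, as predicted by the Hopf--Thurston conjecture.
A proof of the Singer conjecture in dimension four was announced in \cite{OAI26}.
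On the pro-$p$ side, the degree one part of the conjecture becomes the following.

\begin{ques}\label{ques:Singer}
Let $G$ be a pro-$p$ $PD_n$ group with $n \geq 3$.
Do we have $\RG(G) = 0$?
In particular, do we have $\chi(G) \geq 0$ when $n = 4$?
\end{ques}

We will see that this is related to the rational case of Steenrod's realization problem.

\begin{ques}\label{ques:real}
Is every finite-dimensional graded-commutative $\Q$-algebra $A = \bigoplus_{i \geq 0} A^i$ with $A^0 = \Q$ the rational cohomology ring of a finite CW complex?
\end{ques}

The answer to Question \ref{ques:real} is affirmative when $A^1 = 0$, by rational homotopy theory (Quillen \cite{Qui69}, Sullivan \cite{Sul77}).
It is also affirmative for all Poincar\'e algebras of dimension three, which Sullivan \cite{Sul75} realized by closed $3$-manifolds.
Further related results are discussed in \S \ref{ss:prev}.

\subsection{Main results}\label{ss:main}

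We answer Question \ref{ques:Singer} affirmatively under a residual hypothesis on $G$.
We have not been able to remove this hypothesis, so Question \ref{ques:Singer} is left open in full generality.
Our result is nevertheless enough to settle Question \ref{ques:real}, whose answer turns out to be negative.

\subsubsection{The algebraic theorem}

By a {\it tower} of $G$ we mean a sequence $N_1 \supset N_2 \supset \cdots$ of closed normal subgroups with $\bigcap_i N_i = 1$ such that every $G/N_i$ is a non-trivial torsion-free $p$-adic analytic group.
Thus $G$ has a tower if and only if it is residually torsion-free $p$-adic analytic.
For example, this holds if $G$ is residually torsion-free nilpotent.

All our results come from the next theorem, which is proved in \S \ref{sec:alg}.

\begin{thm}[Theorem \ref{thm:alg}]\label{thm:alg1}
Let $G$ be a finitely presented pro-$p$ group with a tower $(N_i)_i$.
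Suppose that $H^2(G, \F_p[[G]]) = 0$ and that $G$ is not the free pro-$p$ product of two non-trivial subgroups.
Then, for all large $i$, the Iwasawa module $H_1(N_i, \F_p)$ is torsion over $\F_p[[G/N_i]]$.
In particular, $\RG(G) = 0$.
\end{thm}

Here is an outline of the proof.
The ranks of the Iwasawa modules are eventually constant along the tower.
From that point on, cocycles with values in $\F_p[[Q]]$, where $Q = G/N_i$, can be lifted up the tower after clearing denominators.
Together with the vanishing of $H^2(G, \F_p[[G]])$, this forces all Massey products of such cocycles to vanish.
If the rank is positive, we thereby obtain a homomorphism from $G$ to the free product $Q \amalg \Z_p$ whose image lies in no conjugate of $Q$.
The Kurosh subgroup theorem and a limit argument then decompose $G$ itself.

\subsubsection{Poincar\'e duality groups}

In \S \ref{sec:PD}, we deduce the following.

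\begin{thm}[Theorem \ref{thm:PD}]\label{thm:PD1}
Let $G$ be a pro-$p$ $PD_n$ group with $n \geq 3$, and suppose that some open subgroup of $G$ has a tower.
Then $\RG(G) = 0$ and $h^1(G) - h^2(G) \leq 1$.
If $n = 4$, then $\chi(G) \geq 0$.
\end{thm}

For $n = 3, 4$, this gives the analogue of the Singer conjecture for these groups in all degrees.
When the quotients in the tower are virtually abelian, we also show that an open subgroup maps onto $\Z_p$ with finitely generated kernel (Theorem \ref{thm:fiber}).

\subsubsection{Topological applications}

In \S \ref{sec:top}, we observe that a tower exists automatically for spaces with torsion-free Koszul cohomology.
As a result, a closed oriented smooth $4$-manifold with such cohomology satisfies $\chi \geq |\sigma|$, where $\sigma$ is the signature (Theorem \ref{thm:Koszul}).
The manifold is not required to be aspherical.
We then construct Koszul Poincar\'e algebras that violate the inequalities of Theorem \ref{thm:PD1}, and arrive at the following.

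\begin{thm}[Theorem \ref{thm:real}]\label{thm:real1}
For every $n \geq 4$, there is a Poincar\'e algebra of dimension $n$ over $\Q$, generated in degree one, that is not isomorphic to $H^*(X, \Q)$ for any finite CW complex $X$.
For $n = 4$, there is an example with Hilbert series $1 + 14t + 24t^2 + 14t^3 + t^4$.
\end{thm}

So the realization theorem of \cite{Sul75} does not extend to any higher dimension, even if manifolds are replaced by arbitrary finite complexes.

\subsection{Review of previous work}\label{ss:prev}

Recent progress on the Singer conjecture concerns discrete groups.
The preprint \cite{OAI26} treats the $L^2$-Betti numbers of finite aspherical Poincar\'e complexes of dimension four.
In characteristic two, Singer vanishing is proved for a class of discrete groups in \cite[\S 9]{LR26}.
That proof uses the vanishing of cohomology with coefficients in a tensor square, and we owe to it the idea of passing to tensor powers with the diagonal action.
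Chen \cite{Che26} treats hyperbolic manifolds with virtually RFRS fundamental group in every characteristic.
For odd $p$, Avramidi--Okun--Schreve \cite{AOS21} showed that the mod $p$ version fails for some aspherical manifolds of high dimension.
Hence one should not expect Theorem \ref{thm:PD1} to extend to all degrees.
None of these results is used in our proofs.

For pro-$p$ groups, Hillman--Schmidt \cite{HS08} and Grunewald--Jaikin-Zapirain--Pinto--Zalesskii \cite{GJPZ14} studied deficiency and Poincar\'e duality in the presence of a finitely generated normal subgroup of infinite index.
Hillman--Kochloukova \cite{HK22} studied the pro-$p$ completions of discrete $PD_n$ groups.
We assume neither a finitely generated normal subgroup nor an underlying discrete $PD_n$ group.
We do not know of a place where Question \ref{ques:Singer} is stated as a conjecture, nor of an earlier answer for residually torsion-free nilpotent groups.
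Theorem \ref{thm:fiber} is modeled on the virtual fibering theorems of Agol \cite{Ago08} and Kielak \cite{Kie20}.

The ring theory that we need is due to Ardakov--Brown \cite{AB07}, who generalized the canonical Ore set of non-commutative Iwasawa theory \cite{CFKSV05}.
The interpretation of Massey products as obstructions to lifting homomorphisms goes back to Dwyer \cite{Dwy75}.
The passage from Koszul cohomology to the pro-$p$ completion rests on a theorem of Positselski--Vishik \cite{PV95}.

Finally, the algebras in Theorem \ref{thm:real1} are exterior versions of those of D'Al\`i--Venturello \cite{DV21}.
They used Nagata idealization to construct commutative Koszul Gorenstein algebras that violate the Charney--Davis inequality.
Our contribution is to show that the exterior versions do not come from finite complexes.

\section{The key algebraic theorem}\label{sec:alg}

Put $k = \F_p$.
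Subgroups of pro-$p$ groups are closed, and homomorphisms and cochains on them are continuous.
We write $\amalg$ for the free pro-$p$ product and $\Phi(G)$ for the Frattini subgroup.
For a profinite space $Z$, we write $k[[Z]]$ for the free profinite vector space on $Z$, and we put $\Omega(H) = k[[H]]$ for a pro-$p$ group $H$.

In this section $G$ is an infinite, finitely presented pro-$p$ group.
A {\it compact module} means a second countable profinite $k$-vector space with a continuous left action.
Completed tensor products $\hotimes$ are taken over $k$ and carry the diagonal action.
If a compact $G$-module $M$ is the limit of a sequence of finite quotients $M_{\nu}$, then $H^2(G, M) = \varprojlim_{\nu} H^2(G, M_{\nu})$, and the groups on the right are finite (see \cite[Chapter II, \S 7]{NSW08}).
In particular, $H^2(G, M)$ is profinite, and there is a natural isomorphism
\begin{equation}\label{eq:triv}
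H^2(G, M \hotimes E) \simeq H^2(G, M) \hotimes E
\end{equation}
whenever $G$ acts trivially on the compact module $E$.

\subsection{Statement of the theorem}\label{ss:state}

Let $Q$ be a non-trivial torsion-free $p$-adic analytic pro-$p$ group.
We use the following known facts.

\begin{itemize}
\item[(i)]
The ring $\Omega(Q)$ is a left and right noetherian domain (\cite[Theorem C]{AB07}).
We write $D(Q)$ for its skew field of fractions.
Ranks of modules and of matrices over $\Omega(Q)$ are computed over $D(Q)$.

\item[(ii)]
Let $Q' \to Q$ be a surjection from another such group.
Then the elements of $\Omega(Q')$ with nonzero image in $\Omega(Q)$ form a left and right Ore set (\cite[Theorem D]{AB07}).
The localization is a local subring of $D(Q')$ with residue skew field $D(Q)$.

\item[(iii)]
Let $Q_0$ be an open normal uniform subgroup of $Q$, and put $Q_{(\nu)} = Q_0^{p^{\nu}}$.
For a finitely generated $\Omega(Q)$-module $M$, the coinvariants satisfy
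\[
\lim_{\nu \to \infty} \frac{\dim_k M_{Q_{(\nu)}}}{[Q: Q_{(\nu)}]}
= \frac{\rank_{\Omega(Q_0)}(M)}{[Q: Q_0]} = \rank_{\Omega(Q)}(M).
\]
The first equality is a theorem of Harris (see \cite[\S 2]{BLLS14}).
The second holds because, for $0 \neq f \in \Omega(Q)$, right multiplication by $f$ is an injective endomorphism of the free $\Omega(Q_0)$-module $\Omega(Q)$ and so has torsion cokernel.
\end{itemize}

Put $d = h^1(G)$ and $r = h^2(G)$, and fix generators $g_1, \dots, g_d$ of $G$.
A minimal presentation gives an exact sequence of left modules
\begin{equation}\label{eq:res}
\Omega(G)^r \overset{\cdot J}{\longrightarrow} \Omega(G)^d \longrightarrow \Omega(G) \longrightarrow k \longrightarrow 0.
\end{equation}
Here $J$ is an $r \times d$ matrix acting on row vectors, and the $i$-th basis vector of $\Omega(G)^d$ is sent to $g_i - 1$.
For a compact $G$-module $M$, evaluation at $g_1, \dots, g_d$ identifies the group of cocycles $Z^1(G, M)$ with the group of column vectors $x \in M^d$ such that $Jx = 0$.

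Suppose now that $Q = G/N$, and write $J_Q$ for the image of $J$ over $\Omega(Q)$.
We put
\[
b(Q) = \rank_{\Omega(Q)} H_1(N, k).
\]
Since $Q \neq 1$, some $g_i - 1$ is nonzero in $\Omega(Q)$.
Hence Shapiro's lemma and \eqref{eq:res} give
\begin{equation}\label{eq:b}
b(Q) = d - 1 - \rank(J_Q) = \rank_{\Omega(Q)} H^1(G, \Omega(Q)),
\end{equation}
where the last group is a right $\Omega(Q)$-module.

\begin{lem}\label{lem:RG}
We have $\RG(G) \leq b(Q)$.
\end{lem}

\begin{proof}
Let $M$ be the cokernel of $\cdot J_Q$, which has rank $b(Q) + 1$.
Let $U_{\nu} \subset G$ be the preimage of $Q_{(\nu)}$.
Taking the $U_{\nu}$-coinvariants of \eqref{eq:res}, we find
\[
\dim_k M_{Q_{(\nu)}} = h^1(U_{\nu}) + [G: U_{\nu}] - 1.
\]
The lemma now follows from (iii).
\end{proof}

The goal of this section is the following.

\begin{thm}\label{thm:alg}
Let $(N_i)_i$ be a tower of $G$ and put $Q_i = G/N_i$.
Suppose that $H^2(G, \Omega(G)) = 0$ and that $G$ is not the free pro-$p$ product of two non-trivial subgroups.
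Then $b(Q_i) = 0$ for all large $i$.
In particular, $\RG(G) = 0$.
\end{thm}

\subsection{Lifting cocycles along the tower}\label{ss:cocycle}

\begin{prop}\label{prop:lift}
Let $G \to Q' \to Q$ be surjections, where $Q'$ and $Q$ are non-trivial, torsion-free, and $p$-adic analytic.
\begin{itemize}
\item[(1)]
We have $b(Q') \leq b(Q)$.
\item[(2)]
Suppose $b(Q') = b(Q)$.
Then, for every $x \in Z^1(G, \Omega(Q))$, there is a nonzero element $s \in \Omega(Q)$ such that $xs$ is in the image of $Z^1(G, \Omega(Q'))$.
\end{itemize}
\end{prop}

\begin{proof}
Let $R \subset D(Q')$ be the local ring in (ii).
By invertible row and column operations over $R$, we can bring $J_{Q'}$ to the form
\[
\begin{pmatrix} 1_{\rho} & 0 \\ 0 & J' \end{pmatrix},
\]
where the entries of $J'$ lie in the maximal ideal.
Then $\rank(J_Q) = \rho$ and $\rank(J_{Q'}) = \rho + \rank(J')$.
In view of \eqref{eq:b}, this proves (1).

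If $b(Q') = b(Q)$, then $J'$ has rank zero over $D(Q')$, so $J' = 0$.
Therefore, the kernel of $J$ on $R^d$ maps onto the kernel of $J$ on $D(Q)^d$.
Choose $\tilde{x} \in R^d$ that lifts $x$ and satisfies $J \tilde{x} = 0$.
By the Ore condition, there is $s' \in \Omega(Q')$ with nonzero image $s \in \Omega(Q)$ such that $\tilde{x} s' \in \Omega(Q')^d$.
Then $\tilde{x} s'$ is a cocycle that lifts $xs$.
\end{proof}

\subsection{Vanishing of Massey products}\label{ss:Massey}

Let $Q$ be a quotient of $G$.
We say that a compact $G$-module is {\it free of level $Q$} if it is a product of at most countably many copies of $\Omega(Q)$.

For $1 \leq j \leq m$, consider the homeomorphism
\begin{equation}\label{eq:shear}
Q^m \to Q \times Q^{m-1},
\qquad
(q_1, \dots, q_m) \mapsto \big(q_j, (q_j^{-1} q_l)_{l \neq j} \big).
\end{equation}
It turns the diagonal left action into the left action on the first factor.
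So it gives an isomorphism $\Omega(Q^m) \simeq \Omega(Q) \hotimes k[[Q^{m-1}]]$, where $G$ acts trivially on the second factor.
In particular, a completed tensor product of free modules of level $Q$ is free of level $Q$.

Our conventions for $1$-cochains are
\[
(\partial c)(g, h) = g c(h) - c(gh) + c(g),
\qquad
(c \cup c')(g, h) = c(g) \otimes g c'(h).
\]

\begin{defn}
Let $m \geq 2$ and let $L_1, \dots, L_m$ be compact $G$-modules.
For $0 \leq i < j \leq m$, put $L_{ij} = L_{i+1} \hotimes \cdots \hotimes L_j$.
A {\it defining system of length $m$} is a family $c$ of cochains $c_{ij} \in C^1(G, L_{ij})$, indexed by $(i, j) \neq (0, m)$, such that
\begin{equation}\label{eq:MC}
\partial c_{ij} + \sum_{i < l < j} c_{il} \cup c_{lj} = 0
\end{equation}
for every $(i, j) \neq (0, m)$.
The cocycles $c_{01}, c_{12}, \dots, c_{m-1, m}$ are its {\it inputs}.
Its {\it value} $o(c) \in H^2(G, L_{0m})$ is the class of the cocycle $\sum_{0 < l < m} c_{0l} \cup c_{lm}$.

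We say that {\it $P(Q, m)$ holds} if $o(c) = 0$ for every defining system $c$ of length $m$ in which $L_1, \dots, L_m$ are free of level $Q$.
\end{defn}

Homomorphisms $L_i \to L_i'$ send defining systems to defining systems, compatibly with inputs and values.
The next lemma is a version of the familiar fact that the first non-trivial Massey products have no indeterminacy.

\begin{lem}\label{lem:Massey}
Let $m \geq 2$, and suppose that $P(Q, m')$ holds for all $2 \leq m' < m$.
Let $L_1, \dots, L_m$ be free of level $Q$, and let $x_i \in Z^1(G, L_i)$.
Then there is a defining system with inputs $x_1, \dots, x_m$, and all such systems have the same value.
\end{lem}

\begin{proof}
We can solve \eqref{eq:MC} for $c_{ij}$ by induction on $j - i$, using $P(Q, j-i)$.
This proves the existence.

Let $c \neq c'$ be two systems with the given inputs.
Choose $(u, v)$ with $c_{uv} \neq c'_{uv}$ and with $v - u$ minimal.
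Then $2 \leq v - u < m$, and $e_{uv} := c'_{uv} - c_{uv}$ is a cocycle.
We claim that, for all the other pairs $(i, j)$ with $i \leq u$ and $j \geq v$, including $(0, m)$, there are cochains $e_{ij} \in C^1(G, L_{ij})$ such that
\begin{equation}\label{eq:e}
\partial e_{ij} + \sum_{i < l \leq u} c_{il} \cup e_{lj} + \sum_{v \leq l < j} e_{il} \cup c_{lj} = 0.
\end{equation}
We construct them by induction on $j - i$.
On the index set $\{i, \dots, u, v, \dots, j\}$, use the entries of $c$ for pairs of indices that are both $\leq u$ or both $\geq v$, and the cochains $e$ already constructed for the remaining pairs other than $(i, j)$.
This is a defining system for the modules
\[
L_{i+1}, \dots, L_u, L_{uv}, L_{v+1}, \dots, L_j.
\]
These modules are free of level $Q$, and there are fewer than $m$ of them.
So the value vanishes, which means exactly that \eqref{eq:e} can be solved.

Put $e_{ij} = 0$ if $i > u$ or $j < v$.
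Then $e_{il} \cup e_{lj} = 0$ for all $i < l < j$, so $c + e$ is a defining system.
By \eqref{eq:e} for $(i, j) = (0, m)$, we have $o(c + e) = o(c)$.
The system $c + e$ agrees with $c'$ at $(u, v)$, and it agrees with $c$ at every other pair with $j - i \leq v - u$.
After finitely many such modifications we reach $c'$, so $o(c') = o(c)$.
\end{proof}

The following is the main step in the proof of Theorem \ref{thm:alg}.

\begin{prop}\label{prop:vanish}
Suppose that $H^2(G, \Omega(G)) = 0$.
Let $(N_i)_i$ be a tower of $G$ such that $b(Q_i)$ is independent of $i$, where $Q_i = G/N_i$.
Then $P(Q_i, m)$ holds for all $i$ and all $m \geq 2$.
\end{prop}

\begin{proof}
We use induction on $m$, treating all levels simultaneously.
Fix a level $Q$ of the tower and a defining system $c$ of length $m$ in free modules of level $Q$.
Both $\hotimes$ and $H^2(G, -)$ commute with products.
So, by applying the coordinate projections, we may assume that $L_1 = \dots = L_m = \Omega(Q)$.
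Then $o(c)$ belongs to the right $\Omega(Q^m)$-module
\[
Y = H^2(G, \Omega(Q^m)).
\]

Let $Q'$ be a deeper level, and let $Y_{Q'} \subset Y$ be the image of $H^2(G, \Omega(Q'^m))$.
This is a right submodule.
We claim that
\begin{equation}\label{eq:claim}
o(c) \in Y_{Q'}.
\end{equation}

Let $x_1, \dots, x_m$ be the inputs of $c$.
By Proposition \ref{prop:lift}(2), there are nonzero elements $s_l \in \Omega(Q)$ and cocycles $x_l' \in Z^1(G, \Omega(Q'))$ that lift $x_l s_l$.
By the induction hypothesis and Lemma \ref{lem:Massey} at level $Q'$, there is a defining system $c'$ with inputs $x_1', \dots, x_m'$.
We now have two defining systems of level $Q$ with inputs $x_1 s_1, \dots, x_m s_m$.
One is the image of $c'$, and the other is obtained from $c$ by the right multiplications by $s_1, \dots, s_m$.
By Lemma \ref{lem:Massey} at level $Q$, their values agree.
Hence
\begin{equation}\label{eq:denom}
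o(c) \cdot (s_1 \otimes \cdots \otimes s_m) \in Y_{Q'}.
\end{equation}

It remains to cancel the elements $s_l$.
Fix $l$.
Since $m \geq 2$, we can choose $j \neq l$.
Apply \eqref{eq:shear} for this $j$ to both $Q'$ and $Q$.
By \eqref{eq:triv} and the surjectivity of $k[[Q'^{m-1}]] \to k[[Q^{m-1}]]$, we obtain
\[
Y/Y_{Q'} \simeq W \hotimes k[[Q^{m-1}]],
\]
where $W$ is the cokernel of $H^2(G, \Omega(Q')) \to H^2(G, \Omega(Q))$.
Under this isomorphism, the right action of the $l$-th factor of $Q^m$ is trivial on $W$ and is the right translation in one coordinate of $Q^{m-1}$.
So, for this action, $Y/Y_{Q'}$ is a product of copies of $\Omega(Q)$.
As $\Omega(Q)$ is a domain, $s_l$ acts injectively on $Y/Y_{Q'}$ through the $l$-th factor.
This is true for each $l$, so \eqref{eq:denom} implies \eqref{eq:claim}.

By compactness, the intersection of the $Y_{Q'}$ over all deeper levels is the image of
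\[
\varprojlim_{Q'} H^2(G, \Omega(Q'^m)) = H^2(G, \Omega(G^m)) \simeq H^2(G, \Omega(G)) \hotimes k[[G^{m-1}]] = 0.
\]
Here we used $\bigcap_i N_i = 1$, and then \eqref{eq:shear} and \eqref{eq:triv} for $G$ itself.
Thus \eqref{eq:claim} gives $o(c) = 0$.
\end{proof}

\subsection{Lifting to a free product}\label{ss:free}

Let $Q$ be a torsion-free quotient of $G$.
Let $\cF$ be the free pro-$p$ group on the profinite space $Q$, with generators $t_q$ ($q \in Q$).
The group $Q$ acts on $\cF$ by left translation of the indices, and the universal properties show that
\[
\cF \rtimes Q \simeq Q \amalg \Z_p.
\]
The Magnus embedding
\[
\cF \hookrightarrow 1 + \prod_{m \geq 1} k[[Q^m]],
\qquad
t_q \mapsto 1 + [q],
\]
is $Q$-equivariant, where the multiplication on the right is concatenation.
It is the inverse limit of the Magnus embeddings for the free pro-$p$ groups on the finite sets $Q/U$, with $U$ open and normal.

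Let $\cF_m \subset \cF$ consist of the elements whose components of degrees $1, \dots, m-1$ vanish.
Then $\cF = \varprojlim_m \cF/\cF_m$, and $\cL_m := \cF_m/\cF_{m+1}$ is central in $\cF/\cF_{m+1}$.
We regard $\cL_m$ as a closed submodule of $k[[Q^m]]$.
For $m = 1$, we have $\cL_1 = \Omega(Q)$.

\begin{lem}\label{lem:split}
The $\Omega(Q)$-module $\cL_m$ is a direct summand of $k[[Q^m]]$.
\end{lem}

\begin{proof}
For the free pro-$p$ group on a finite set $Z$, the corresponding subspace of $k[Z^m]$ is the degree $m$ part of the free restricted Lie algebra on $Z$ (Lazard \cite{Laz54}).
It is spanned by $p$-power powers of iterated commutators of the generators.
Each of these is supported on a single orbit of the symmetric group $\mathfrak{S}_m$ in $Z^m$.
Passing to the limit, we see that $\cL_m$ is stable under the projection $k[[Q^m]] \to k[[T]]$ for every open and closed $\mathfrak{S}_m$-stable subset $T \subset Q^m$.

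The group $Q$ acts freely on the profinite space $Q^m/\mathfrak{S}_m$.
Indeed, an element that fixes a point permutes a non-empty finite subset of $Q$ by left translation, so it has finite order.
A free action of a profinite group on a profinite space admits a continuous section (\cite[Lemma 5.6.5]{RZ10}).
Hence there is a continuous map $f: Q^m \to Q$ that is $\mathfrak{S}_m$-invariant and $Q$-equivariant.

Put $M = k[[Q^m]]/\cL_m$.
For an open normal subgroup $U$ of $Q$, the sets $f^{-1}(qU)$ form a partition of $Q^m$ that is permuted simply transitively by $Q/U$.
By the first paragraph, $\cL_m$ decomposes along this partition.
Hence $M$ is induced from $U$.
By Shapiro's lemma, the restriction $H^1(Q, M^{\vee}) \to H^1(U, M^{\vee})$ is injective, where $M^{\vee}$ is the Pontryagin dual.
Since $M^{\vee}$ is discrete, every class vanishes on some $U$.
Therefore, $\Ext^1_{\Omega(Q)}(M, k) = H^1(Q, M^{\vee}) = 0$.
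As $k$ is the only simple compact $\Omega(Q)$-module, $M$ is projective, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:free}
Suppose that $P(Q, m)$ holds for all $m \geq 2$ and that $H^1(G, \Omega(Q)) \neq 0$.
Then there is a homomorphism $\rho: G \to \cF \rtimes Q$ that lifts the projection $G \to Q$ and whose image is not contained in any conjugate of $Q$.
\end{prop}

\begin{proof}
Choose a cocycle $x: G \to \Omega(Q) = \cF/\cF_2$ with nonzero class.
We lift it step by step to a map $c: G \to \cF$ that satisfies the cocycle identity $c(gh) = c(g) \cdot {}^g c(h)$.

Let $m \geq 2$, and suppose that we have a cocycle $G \to \cF/\cF_m$ lifting $x$.
Lift it to a continuous map $\tilde{c}: G \to \cF/\cF_{m+1}$, and write $c_l: G \to k[[Q^l]]$ ($1 \leq l \leq m$) for the Magnus components of $\tilde{c}$.
In degrees less than $m$, the cocycle identity says that $c_{ij} := c_{j-i}$ is a defining system of length $m$.
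The element
\[
z(g, h) = \tilde{c}(g) \cdot {}^g \tilde{c}(h) \cdot \tilde{c}(gh)^{-1}
\]
lies in $\cL_m$, and comparing the components of degree $m$ gives
\[
z = \partial c_m + \sum_{0 < l < m} c_l \cup c_{m-l}.
\]
By $P(Q, m)$, we have $z = \partial u$ for some $u \in C^1(G, k[[Q^m]])$.
After composing $u$ with a retraction given by Lemma \ref{lem:split}, we may assume that $u$ takes values in $\cL_m$.
Then $g \mapsto u(g)^{-1} \tilde{c}(g)$ is a cocycle with values in $\cF/\cF_{m+1}$ that lifts the given one.
In the limit we obtain $c$.

Put $\rho(g) = c(g) \bar{g}$, where $\bar{g} \in Q$ is the image of $g$.
Every conjugate of $Q$ has the form $w Q w^{-1}$ with $w \in \cF$.
If it contained $\rho(G)$, we would have $c(g) = w \cdot {}^g w^{-1}$ for all $g$.
Then $x$ would be a coboundary, contrary to its choice.
\end{proof}

\subsection{Proof of Theorem \ref{thm:alg}}\label{ss:pf}

We need one more lemma, which says that free decompositions pass to the limit.

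\begin{lem}\label{lem:limit}
Suppose that, for every open normal subgroup $V$ of $G$, there is a surjection from $G$ onto a free product of two non-trivial pro-$p$ groups whose kernel is contained in $V$.
Then $G$ is the free pro-$p$ product of two non-trivial subgroups.
\end{lem}

\begin{proof}
Take a decreasing cofinal sequence of open normal subgroups $V_{\nu} \subset \Phi(G)$, and corresponding surjections $G \to A_{\nu} \amalg B_{\nu}$.
These are isomorphisms on the Frattini quotients.
So we can choose generators $y_{\nu, 1}, \dots, y_{\nu, d}$ of $G$ and an integer $0 < e_{\nu} < d$ such that the first $e_{\nu}$ of them map to generators of $A_{\nu}$ and the others map to generators of $B_{\nu}$.
Passing to a subsequence, we may assume that $e_{\nu} = e$ is constant and that $y_{\nu, i}$ converges to some $y_i$.
The elements $y_1, \dots, y_d$ form a basis of $G/\Phi(G)$.
Let $A$ and $B$ be the subgroups generated by $y_1, \dots, y_e$ and by $y_{e+1}, \dots, y_d$, respectively.
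They are non-trivial and generate $G$.

To prove $G = A \amalg B$, it is enough to extend to $G$ any pair of homomorphisms $\alpha: A \to P$ and $\beta: B \to P$ into a finite $p$-group $P$.
Since there are only finitely many homomorphisms $G \to P$, we can choose an open normal subgroup $V$ that is killed by all of them and satisfies $\alpha(A \cap V) = \beta(B \cap V) = 1$.
Take $\nu$ so large that $V_{\nu} \subset V$ and $y_{\nu, i} \equiv y_i \bmod V$ for all $i$.
Then the map $A_{\nu} \amalg B_{\nu} \to G/V$ sends $A_{\nu}$ onto $AV/V$ and $B_{\nu}$ onto $BV/V$.
Composing with $\alpha$ and $\beta$ on the two factors, we get a homomorphism
\[
\psi: G \to A_{\nu} \amalg B_{\nu} \to P.
\]
It sends $y_{\nu, i}$ to $\alpha(y_i)$ for $i \leq e$ and to $\beta(y_i)$ for $i > e$.
Since $\psi(V) = 1$, we have $\psi(y_i) = \psi(y_{\nu, i})$.
Thus $\psi$ extends $\alpha$ and $\beta$.
\end{proof}

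\begin{proof}[Proof of Theorem \ref{thm:alg}]
By Proposition \ref{prop:lift}(1), the non-negative integers $b(Q_i)$ form a non-increasing sequence.
After discarding finitely many terms of the tower, we may assume that they are all equal to some $b$.
Suppose that $b > 0$.
Then $d \geq 2$ by \eqref{eq:b}.

Let $V$ be an open normal subgroup of $G$.
By compactness, there is $i$ such that $N_i \subset V \cap \Phi(G)$.
Put $Q = Q_i$.
Proposition \ref{prop:vanish} and \eqref{eq:b} show that the hypotheses of Proposition \ref{prop:free} are satisfied.
So we obtain $\rho: G \to Q \amalg \Z_p$ with $\Ker(\rho) \subset N_i$ such that $H = \rho(G)$ lies in no conjugate of $Q$.

We now apply the Kurosh subgroup theorem of Herfort--Ribes \cite{HR87}.
It says that a finitely generated subgroup of a free pro-$p$ product is the free product of a free pro-$p$ group and of finitely many of its intersections with conjugates of the factors.
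Thus $H$ is a free product of finitely many non-trivial groups, each of which is procyclic or is contained in a conjugate of $Q$.
The group $H$ is not procyclic, because it maps onto $G/\Phi(G)$ and $d \geq 2$.
So there are at least two factors.

Since $V$ was arbitrary, Lemma \ref{lem:limit} shows that $G$ is a non-trivial free product, which is a contradiction.
Therefore, $b = 0$.
The assertion on $\RG(G)$ follows from Lemma \ref{lem:RG}.
\end{proof}

\begin{rem}
For a group without a tower, one could try to work with finite quotients instead.
Two steps then break down.
The normalized ranks need not stabilize, so Proposition \ref{prop:lift}(2) is no longer available.
Also, a non-trivial finite $p$-group $Q$ does not act freely on $Q^p/\mathfrak{S}_p$, so the proof of Lemma \ref{lem:split} fails.
\end{rem}

\section{Application to Poincar\'e duality groups}\label{sec:PD}

\subsection{Growth of cohomology}\label{ss:growth}

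Let $G$ be a pro-$p$ $PD_n$ group, and put $\chi(G) = \sum_i (-1)^i h^i(G)$.
We recall some standard properties (see \cite[Chapter III, \S\S 3, 4, and 7]{NSW08}).
The group $G$ is finitely presented.
Every open subgroup $U$ is a $PD_n$ group and satisfies $\chi(U) = [G: U] \chi(G)$.
Moreover, for $i < n$, we have
\[
H^i(G, \Omega(G)) = \varprojlim_{U} H^i(U, k) = 0,
\]
where the limit is taken with respect to the corestriction maps.

\begin{lem}\label{lem:PD}
If $n \geq 3$, then $H^2(G, \Omega(G)) = 0$ and $G$ is not a non-trivial free pro-$p$ product.
\end{lem}

\begin{proof}
The first assertion was just recalled.
Suppose $G = A \amalg B$ with $A, B \neq 1$.
In positive degrees, $H^*(G, k)$ is the direct sum of $H^*(A, k)$ and $H^*(B, k)$, and products between the two summands vanish.
Since $h^n(G) = 1$, we may assume $H^n(B, k) = 0$.
Then the nonzero space $H^1(B, k)$ pairs trivially with $H^{n-1}(G, k)$, which contradicts the duality.
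\end{proof}

In the following, limits are taken over the directed set of open subgroups of $G$.

\begin{thm}\label{thm:PD}
Let $G$ be a pro-$p$ $PD_n$ group with $n \geq 3$.
Suppose that some open subgroup of $G$ has a tower.
\begin{itemize}
\item[(1)]
We have $\RG(G) = 0$, and $\lim_U h^i(U)/[G: U] = 0$ for $i = 1$ and $i = n-1$.
\item[(2)]
We have $h^1(G) - h^2(G) \leq 1$.
\item[(3)]
If $n = 4$, then $\chi(G) = \lim_U h^2(U)/[G: U] \geq 0$.
\end{itemize}
\end{thm}

\begin{proof}
(1)
By Lemma \ref{lem:PD} and Theorem \ref{thm:alg}, the open subgroup in question has rank gradient zero.
Hence so does $G$.
By Schreier's inequality, $(h^1(U) - 1)/[G: U]$ does not increase as $U$ shrinks, so it tends to zero.
We also have $h^{n-1}(U) = h^1(U)$ by the duality.

(2)
Taking the $U$-coinvariants of \eqref{eq:res} and counting dimensions, we get
\[
h^1(U) - 1 \geq [G: U] \big( h^1(G) - h^2(G) - 1 \big).
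\]
So the claim follows from (1).

(3)
We have $[G: U] \chi(G) = \chi(U) = 2 - 2 h^1(U) + h^2(U)$.
Divide by $[G: U]$ and use (1).
\end{proof}

\subsection{Virtual fibering}\label{ss:fiber}

Theorem \ref{thm:alg} gives more than the vanishing of the rank gradient, since it produces a torsion Iwasawa module at a fixed level of the tower.
The next result uses this.

\begin{thm}\label{thm:fiber}
Let $G$ be a pro-$p$ $PD_n$ group with $n \geq 3$.
Suppose that $G$ has a tower $(N_i)_i$ such that every $G/N_i$ is virtually abelian.
Then there are an open subgroup $U$ of $G$ and a surjection $\phi: U \to \Z_p$ whose kernel is finitely generated.
\end{thm}

\begin{proof}
By Lemma \ref{lem:PD} and Theorem \ref{thm:alg}, we can choose $N = N_i$ with $b(G/N) = 0$.
Take an open normal subgroup $U \supset N$ with $U/N \simeq \Z_p^e$, where $e \geq 1$.
By (iii) in \S \ref{ss:state}, the module $H_1(N, k)$ is torsion over $\Omega(U/N) = k[[T_1, \dots, T_e]]$.
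By \eqref{eq:b} for $U$, the matrix $J$ of $U$ has a minor of size $h^1(U) - 1$ that is nonzero over this ring.
Call it $f$.

Choose integers $0 = \nu_1 \ll \nu_2 \ll \cdots \ll \nu_e$.
Then $f(T^{p^{\nu_1}}, \dots, T^{p^{\nu_e}}) \neq 0$.
Indeed, order the monomials of $f$ lexicographically, comparing the exponents of $T_e$ first.
If the $\nu_j$ grow fast enough, the smallest monomial is the only one that attains the least degree in $T$.

This substitution is induced by the surjection $\phi: U \to \Z_p^e \to \Z_p$ that sends the $j$-th basis vector to $p^{\nu_j}$.
By \eqref{eq:b} again, $H_1(\Ker \phi, k)$ is a finitely generated torsion $k[[T]]$-module.
It is therefore finite, which means that $\Ker \phi$ is finitely generated.
\end{proof}

\section{Topological applications}\label{sec:top}

\subsection{Spaces with Koszul cohomology}\label{ss:Koszul}

A graded algebra $A$ over a field $K$ with $A^0 = K$ is {\it Koszul} if $\Ext^i_A(K, K)$ is concentrated in internal degree $i$ for every $i$.
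Such an algebra is generated in degree one and defined by quadratic relations.

For a graded algebra $H$, let $qH$ be the algebra generated by $H^1$ subject to the relations $\Ker(H^1 \otimes H^1 \to H^2)$.
We use the following result.

\begin{thm}[{Positselski--Vishik \cite[Main Theorem]{PV95}}]\label{thm:PV}
Let $C$ be a conilpotent coalgebra over a field, and let $H$ be its cohomology algebra.
Suppose that $qH$ is Koszul and that $qH \to H$ is bijective in degree two and injective in degree three.
Then $qH \to H$ is an isomorphism.
Moreover, $H$ is isomorphic to the cohomology algebra of $\gr C$, the graded coalgebra associated with the coaugmentation filtration.
\end{thm}

In this situation, the cohomology of $\gr C$ is generated by its first cohomology group, so its $i$-th cohomology group lies in internal degree $i$.
If $H^1$ is finite-dimensional, the Euler characteristic of the cobar complex then gives
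\begin{equation}\label{eq:Hilb}
\Big( \sum_j \dim(\gr_j C) \, t^j \Big) \Big( \sum_i \dim(H^i) (-t)^i \Big) = 1.
\end{equation}

\begin{prop}\label{prop:Koszul}
Let $X$ be a connected finite CW complex, and let $G$ be the pro-$p$ completion of $\pi = \pi_1(X)$.
Suppose that $H^*(X, \Z)$ has no $p$-torsion, that $H^*(X, \F_p)$ is Koszul, and that $H^1(X, \F_p) \neq 0$.
Then $H^*(G, \F_p) \simeq H^*(X, \F_p)$, and $G$ has a tower with nilpotent quotients.
\end{prop}

\begin{proof}
The algebra $H^*(X, \Z_{(p)})$ is free over $\Z_{(p)}$.
The universal coefficient theorem, applied to its bar complex, shows that $H^*(X, \Q)$ is Koszul as well.
It has the same Hilbert series as $H^*(X, \F_p)$.

Let $K$ be $\F_p$ or $\Q$, and let $I_K \subset K[\pi]$ be the augmentation ideal.
Consider the conilpotent coalgebra
\[
C_K = \varinjlim_j \Hom_K(K[\pi]/I_K^j, K),
\]
which we regard as a space of functions on $\pi$.
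Its cobar complex is a subcomplex of the cochain complex of $\pi$.
So its cohomology algebra $H_K$ comes with homomorphisms
\[
H_K \to H^*(\pi, K) \to H^*(X, K).
\]
Both maps are bijective in degree one and injective in degree two.
To see the injectivity of the first one, let $f$ be a function on $\pi$ with $\partial f \in C_K \otimes C_K$.
Then $\partial f$ kills $I_K^j \otimes I_K^j$ for some $j \geq 1$, so $f$ kills $I_K^{2j}$ and belongs to $C_K$.

Since $H^*(X, K)$ is quadratic, it follows that $H_K \to H^*(X, K)$ is bijective in degree two and that the composite $qH_K \to H_K \to H^*(X, K)$ is an isomorphism.
Hence Theorem \ref{thm:PV} applies and gives $H_K \simeq H^*(X, K)$.
For $K = \F_p$, we have $\Omega(G) = \varprojlim_j \F_p[\pi]/I_{\F_p}^j$, so $C_K$ is the coalgebra of continuous functions on $G$.
This proves the first assertion.

By \eqref{eq:Hilb}, the dimension of $K[\pi]/I_K^j$ is the same for $K = \F_p$ and for $K = \Q$.
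Let $I \subset \Z[\pi]$ be the augmentation ideal.
It follows that the finitely generated $\Z_p$-module $R_j = \Z_p \otimes \Z[\pi]/I^j$ is free.
Therefore, $1 + I R_j$ is a torsion-free nilpotent $p$-adic analytic pro-$p$ group.
Let $N_j$ be the kernel of $G \to 1 + I R_j$.
We have $\bigcap_j N_j = 1$, because $\Omega(G) = \varprojlim_j R_j/p R_j$.
For $j \geq 2$, we have $N_j \neq G$, because $H^1(X, \F_p) \neq 0$.
Thus $(N_j)_{j \geq 2}$ is a tower.
\end{proof}

We write $b_i(X)$ for the rational Betti numbers of $X$.

\begin{thm}\label{thm:Koszul}
Let $X$ be a connected finite CW complex.
Suppose that, for some prime $p$, the cohomology $H^*(X, \Z)$ has no $p$-torsion and $H^*(X, \F_p)$ is a Koszul Poincar\'e algebra of dimension $n \geq 3$.
\begin{itemize}
\item[(1)]
We have $b_1(X) - b_2(X) \leq 1$.
\item[(2)]
If $n = 4$, then $\chi(X) \geq 0$.
\item[(3)]
If $X$ is a closed oriented smooth $4$-manifold, then $\chi(X) \geq |\sigma(X)|$.
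\end{itemize}
\end{thm}

\begin{proof}
The algebra $H^*(X, \F_p)$ is generated in degree one, so $H^1(X, \F_p) \neq 0$.
By Proposition \ref{prop:Koszul}, the pro-$p$ completion $G$ of $\pi_1(X)$ is a $PD_n$ group with a tower, and $h^i(G) = b_i(X)$ for all $i$.
So (1) and (2) follow from Theorem \ref{thm:PD}.

For (3), let $X_U$ be the finite cover of $X$ that corresponds to an open subgroup $U$ of $G$.
We have $|\sigma(X_U)| \leq b_2(X_U)$ and $b_1(X_U) \leq h^1(U)$.
Since $\chi$ and $\sigma$ are multiplicative in finite covers, we obtain
\[
[G: U] \big( \chi(X) - |\sigma(X)| \big) \geq 2 - 2 h^1(U).
\]
The claim now follows from $\RG(G) = 0$.
\end{proof}

\subsection{Non-realizable Poincar\'e algebras}\label{ss:real}

We adapt the idealization construction of \cite{DV21}.
Fix integers $n \geq 4$ and $\ell \geq 2$.
Let $B$ be the integral cohomology ring of the product of $n-1$ copies of a wedge of $\ell$ circles.
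It is the exterior algebra on generators $x_{s, i}$ ($1 \leq s \leq n-1$, $1 \leq i \leq \ell$) modulo the relations $x_{s, i} x_{s, j} = 0$.

Put $M = \Hom(B, \Z)$, graded by $M^i = \Hom(B^{n-i}, \Z)$.
It is a $B$-bimodule by the rules
\[
(fb)(b') = f(bb'),
\qquad
bf = (-1)^{\deg(b) \deg(f)} fb.
\]
We define $A = A(n, \ell)$ to be the ring $B \oplus M$ in which the product of any two elements of $M$ is zero.
It is graded-commutative and free over $\Z$, with Hilbert series
\begin{equation}\label{eq:hA}
h_A(t) = (1 + \ell t)^{n-1} + t (\ell + t)^{n-1}.
\end{equation}

\begin{prop}\label{prop:A}
For every field $K$, the algebra $A \otimes K$ is a Koszul Poincar\'e algebra of dimension $n$.
\end{prop}

\begin{proof}
We have $A^n = M^n \simeq \Z$ by evaluation at $1$.
Up to sign, the multiplication pairing is the direct sum of the evaluation pairings between $M$ and $B$.
So $A \otimes K$ is a Poincar\'e algebra of dimension $n$.

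For $I = (I_1, \dots, I_{n-1}) \in \{1, \dots, \ell\}^{n-1}$, let $a_I \in M^1$ be dual to the monomial $x_{1, I_1} \cdots x_{n-1, I_{n-1}}$ with respect to the monomial basis of $B$.
Every element of the dual basis of $M$ is, up to sign, the product of some $a_I$ and a monomial of $B$.
Hence $A \otimes K$ is a quotient of the exterior algebra on the $x_{s, i}$ and the $a_I$.
Let $I[s]$ be obtained from $I$ by replacing its $s$-th entry by $1$.
Then we have the relations
\begin{gather*}
x_{s, i} x_{s, j} = 0,
\qquad
a_I a_{I'} = 0,
\qquad
a_I x_{s, i} = 0 \quad (i \neq I_s),\\
a_I x_{s, I_s} = a_{I[s]} x_{s, 1} \quad (I_s \neq 1).
\end{gather*}
In the last relation, both sides equal $(-1)^{s-1}$ times the dual of the monomial $\prod_{u \neq s} x_{u, I_u}$.

Take a degree-lexicographic order in which every $x_{s, i}$ is larger than every $a_I$, and $x_{s, i} > x_{s, 1}$ for $i > 1$.
Then the left hand sides above are the leading terms.
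There are two kinds of exterior monomials that are divisible by none of them.
\begin{itemize}
\item
The monomials in the $x_{s, i}$ that use each $s$ at most once.
Their generating series is $(1 + \ell t)^{n-1}$.
\item
The monomials $a_I \prod_{s \in \Sigma} x_{s, 1}$ with $\Sigma \subset \{s \mid I_s = 1\}$.
Their generating series is $t(\ell + t)^{n-1}$.
\end{itemize}
These monomials span $A \otimes K$, so by \eqref{eq:hA} they form a basis.
Therefore, the relations above form a quadratic Gr\"obner basis of the defining ideal.
A quotient of an exterior algebra by an ideal with a quadratic Gr\"obner basis is Koszul (see \cite[Chapter 4]{PP05}).
\end{proof}

\begin{thm}\label{thm:real}
Suppose either that $n = 4$ and $\ell \geq 2$, or that $n \geq 5$ and $\ell$ is sufficiently large in terms of $n$.
Then there is no finite CW complex $X$ such that $H^*(X, \Q) \simeq A(n, \ell) \otimes \Q$ as graded algebras.
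\end{thm}

\begin{proof}
Suppose that such an $X$ exists.
It is connected, since $A^0 = \Z$.
For all but finitely many primes $p$, the cohomology $H^*(X, \Z)$ has no $p$-torsion, and the given isomorphism identifies the lattices $H^*(X, \Z_{(p)})$ and $A \otimes \Z_{(p)}$.
For such a prime, we have $H^*(X, \F_p) \simeq A \otimes \F_p$.
So Theorem \ref{thm:Koszul} applies to $X$ by Proposition \ref{prop:A}.

If $n = 4$, then \eqref{eq:hA} gives
\[
\chi(X) = h_A(-1) = -2 (\ell - 1)^3 < 0,
\]
contrary to Theorem \ref{thm:Koszul}(2).
If $n \geq 5$, then \eqref{eq:hA} gives
\[
b_1(X) - b_2(X) = \ell^{n-1} - (n-1) \ell^{n-2} - \binom{n-1}{2} \ell^2 + (n-1) \ell.
\]
This is greater than $1$ for large $\ell$, contrary to Theorem \ref{thm:Koszul}(1).
\end{proof}

The case $(n, \ell) = (4, 2)$ gives the Hilbert series stated in Theorem \ref{thm:real1}.

\begin{rem}
The Koszul dual of $A(4, 2) \otimes \Q$ is the enveloping algebra of a graded Lie algebra whose cohomology ring is $A(4, 2) \otimes \Q$.
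This Lie algebra is residually nilpotent, its cohomology is a Poincar\'e algebra of dimension four, and its Euler characteristic is $-2$.
So the analogue of Theorem \ref{thm:PD} for Lie algebras is false.
This is consistent with our use of the Kurosh subgroup theorem in \S \ref{ss:pf}, which fails for Lie algebras by an example of Shirshov \cite{Shi62}.
\end{rem}

\end{document}
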